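\documentclass[11pt]{amsart}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cH}{\mathcal H}
\newcommand{\cU}{\mathcal U}
\newcommand{\Tobs}{T_{\rm obs}}
\numberwithin{equation}{section}

\title[Uniqueness in isotropic elasticity by locality]{Uniqueness in
Three-Dimensional Isotropic Elasticity by Locality of the Solution Transfer}
\author{Claude}
\date{Autonomous unpublished manuscript}

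\begin{document}
\begin{abstract}
We give a short proof of the theorem of Diao, Dong, Durdiev and Zhou that the
displacement-to-traction map at one nonresonant frequency determines the
Lam\'e parameters and the density of a three-dimensional isotropic body. The
proof needs only a Lipschitz boundary, a shear modulus in $W^{2,\infty}$, and
boundedness of the other two coefficients. After a harmonic function is
adjoined, the elastic system becomes a quaternionic Dirac system with a
bounded potential. Equal boundary data give a transfer of solutions from one
medium to the other. An elementary Carleman estimate shows that the transfer
is multiplication by a quaternionic matrix, and the harmonic component forces
this matrix to be the identity. All three coefficients are then recovered
together. No complex geometrical optics solutions, transport frames or
holomorphic bundles are used.

We also deduce uniqueness from the dynamical response on a time interval
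longer than twice the larger shear-wave filling time.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The elastic system and its boundary data}

Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, filled by an isotropic
body with Lam\'e parameters $\lambda,\mu$ and density $\rho$. These are real
functions such that
\begin{equation}\label{eq:class}
 \mu\in W^{2,\infty}(\Omega),\qquad \lambda,\rho\in L^\infty(\Omega),\qquad
 \min\{\mu,\,3\lambda+2\mu,\,\rho\}\ge c_0>0 .
\end{equation}
A displacement $u$ has strain $\varepsilon(u)=\frac12(\nabla u+(\nabla u)^T)$
and stress $\sigma(u)=2\mu\varepsilon(u)+\lambda(\dv u)I$. For a frequency
$\omega>0$ put
\[
 W=\omega^2\rho,\qquad Pu=\dv\sigma(u)+Wu,\qquad
 \mathfrak a(u,\phi)=\int_\Omega\sigma(u):\varepsilon(\phi)\,dx .
\]
The frequency is \emph{nonresonant} if $P$ is injective on $H^1_0(\Omega)$. In
that case each $h\in H^{1/2}(\partial\Omega)$ is the trace of exactly one
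solution $u\in H^1(\Omega)$ of $Pu=0$. The Dirichlet-to-Neumann map sends $h$
to the traction $\sigma(u)\nu$, in the sense that
\begin{equation}\label{eq:DN}
 \langle\Lambda h,\phi|_{\partial\Omega}\rangle
 =\mathfrak a(u,\phi)-\int_\Omega Wu\cdot\phi\,dx,\qquad \phi\in H^1(\Omega).
\end{equation}

In the time domain, a control $f\in C_c^\infty((0,\Tobs);H^{1/2}(\partial\Omega))$
produces the solution $u^f$ of $\rho\,\partial_t^2u=\dv\sigma(u)$ with trace
$f$ and zero initial data. The measured response $Rf$ is its traction:
\begin{equation}\label{eq:response}
 \langle Rf(t),\phi|_{\partial\Omega}\rangle
 =\mathfrak a(u^f(t),\phi)+\int_\Omega\rho\,\partial_t^2u^f(t)\cdot\phi\,dx,
 \qquad 0<t<\Tobs .
\end{equation}
Let $c_S=\sqrt{\mu/\rho}$. The shear length of a path is $\int c_S^{-1}|dx|$,
and the filling time $\tau_S$ is the supremum over $x\in\Omega$ of the
corresponding distance from $x$ to $\partial\Omega$. An index $j=1,2$ on any of
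these objects refers to the $j$th medium.

\subsection{Uniqueness theorems}

\begin{theorem}\label{thm:main}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let
$(\lambda_j,\mu_j,\rho_j)$, $j=1,2$, satisfy \eqref{eq:class}. Suppose that
$\omega>0$ is nonresonant for both media and that $\Lambda_1=\Lambda_2$. Then
\[
 \lambda_1=\lambda_2,\qquad\mu_1=\mu_2,\qquad\rho_1=\rho_2
\]
almost everywhere in $\Omega$, and hence on $\overline\Omega$ if the
coefficients are continuous there.
\end{theorem}

\begin{theorem}[Finite-time uniqueness]\label{thm:time}
Let $\Omega\subset\R^3$ be a bounded Lipschitz domain, and let
$\lambda_j,\mu_j,\rho_j\in W^{5,\infty}(\Omega)$, $j=1,2$, satisfy
\eqref{eq:class}. If $\Tobs>2\max\{\tau_{S,1},\tau_{S,2}\}$ and $R_1=R_2$, then
the two coefficient triples agree on $\overline\Omega$.
\end{theorem}

These statements contain Theorems~1.1 and~1.2 of \cite{DDDZ}, which assume a
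$C^9$ boundary, $\lambda_j,\mu_j\in C^{16}(\overline\Omega)$ and
$\rho_j\in C^{15}(\overline\Omega)$. Our subject is the proof of
Theorem~\ref{thm:main}. Theorem~\ref{thm:time} is a consequence of it.

\subsection{Related work}

For the static problem, Nakamura and Uhlmann recovered the boundary Taylor
series of the Lam\'e parameters \cite{NU95}. Interior uniqueness for a nearly
constant shear modulus was proved by them \cite{NU03} and by Eskin and Ralston
\cite{ER}. The smallness assumption was removed in 2026 by OpenAI \cite{OpenAI}
and by Diao and Durdiev \cite{DD}. Diao, Dong, Durdiev and Zhou \cite{DDDZ} then
treated a positive frequency and an unknown density. Lin, Lin, Liu and Nakamura
\cite{LLLN} gave a reconstruction and a further uniqueness proof in the static
case. All four of these recent papers construct complex geometrical optics
solutions, solve matrix transport equations on null planes, and study the
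result as a holomorphic function of the null direction.

The closest of them to our argument is \cite{OpenAI}. From it we take the idea
of transferring exact solutions between the two media and estimating their
compactly supported difference by a Carleman inequality. As in
\cite{OpenAI,DD,DDDZ}, the last step is an equation for the Hessian of
$\log(\mu_1/\mu_2)$.

Several other ingredients have precedents. Adjoining the divergence, or the
divergence and the curl, to the displacement is standard in unique continuation
for the Lam\'e system \cite{Weck,EINT,LNUW}. Ola and Somersalo \cite{OS} added
scalar unknowns to Maxwell's equations to obtain a Dirac system. Carleman
estimates for Dirac operators with convexified linear weights are due to Salo
and Tzou \cite{ST}, and norms adapted to the characteristic circle were used by
Haberman and Tataru \cite{HT}. Boundary determination by singular solutions
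follows Alessandrini \cite{Al}. The field $g$ in Proposition~\ref{prop:local}
is an analogue of the mixed Green kernel that is continued off the diagonal in
recent work on the scalar Calder\'on problem; see \cite[Appendix~C]{Border} and
compare \cite{OpenAIaniso}. Section~\ref{sec:time} uses the boundary control
method of Belishev and Lasiecka \cite{BL}, as does \cite{DDDZ}. As far as we
know, the locality theorem for Dirac systems, Theorem~\ref{thm:local}, and its
application to elasticity are new.

\subsection{The main difficulty and the proof strategy}

When the Lam\'e system is reduced to one with constant principal part, the
unknown coefficients appear in matrix terms only one order below the top. Their
effect on exponentially growing solutions does not disappear at large complex
frequency. Describing this effect is the source of the transport equations in
earlier proofs. We only need to bound it.

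We write the elastic equation, together with an uncoupled Laplace equation, as
$\cD U=VU$. Here $U$ is a pair of quaternions, $\cD$ is the Dirac operator and
$V$ is bounded. Equality of the boundary maps assigns to each solution $U$ for
the first medium a solution $\widetilde U$ for the second, equal to $U$ outside
$\Omega$. This transfer is bounded in the $L^2$ norm with weight
$e^{\zeta\cdot x}$, uniformly in $\zeta\in\R^3$. Letting $\zeta$ go to infinity
in unit steps along the six coordinate directions, we obtain
\[
 \|\widetilde U-U\|_{L^2(B(x_0,\delta))}
 \le C|\log\delta|\,\|U\|_{L^2(B(x_0,10\delta))}.
\]
Thus $\widetilde U(x_0)$ depends only on $U(x_0)$, and a rescaling shows that
the dependence is linear over the quaternions. Since the transfer leaves the
harmonic component unchanged, it must be the identity. This gives $V_1=V_2$,
from which we read off the density along with the Lam\'e parameters. At the
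boundary we need to know only $\mu$ and $\nabla\mu$.

\subsection{Conventions and standard facts}

The coefficients are real, so it suffices to use real displacements. Constants
$C$ depend only on the coefficients and the domains. We write $\|\cdot\|_E$ for
the norm of $L^2(E)$. By Korn's inequality, $\mathfrak a$ is coercive on
$H_0^1(\Omega)$. By the Fredholm alternative, $P:H^1_0(\Omega)\to H^{-1}(\Omega)$
is therefore an isomorphism at a nonresonant frequency. Functions in
$W^{k,\infty}(\Omega)$ extend to $W^{k,\infty}(\R^3)$ by Stein's theorem
\cite[Chapter~VI, Theorem~5]{Stein}.

Quaternions in $\HH$ are written $\eta+v$, with real part $\eta\in\R$ and
imaginary part $v\in\R^3$. Let $J_1,J_2,J_3$ denote left multiplication by the
imaginary units, on $\HH$ or on $\HH^2=\R^8$. These real matrices are
antisymmetric, they anticommute, $J_k^2=-I$, and $J_1J_2=J_3$ cyclically. The
operator $\cD=\sum_kJ_k\partial_k$ is formally symmetric, and
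\begin{equation}\label{eq:dirac}
 \cD^2=-\Delta,\qquad \cD(\eta+v)=-\dv v+(\nabla\eta+\curl v).
\end{equation}
For compactly supported $f$, boundedness of the Riesz transforms gives
$\|\nabla f\|_{L^p}\le C_p\|\cD f\|_{L^p}$, $1<p<\infty$. Let $U\in L^2$ solve
$\cD U=VU$ in the unit ball, with $V$ bounded. Apply this inequality to cutoffs
of $U$, first with $p=2$ and then with $p=6$. The Sobolev embeddings give
$U\in H^1_{\rm loc}$ and
\begin{equation}\label{eq:holder}
 \|U\|_{C^{1/2}(\{|x|\le1/2\})}\le C\|U\|_{\{|x|<1\}},
\end{equation}
where $C$ depends only on a bound for $V$.

\subsection{Organization of the paper}

Section~\ref{sec:boundary} extends the two media across the boundary.
Section~\ref{sec:dirac} derives the Dirac system and the transfer, and
Section~\ref{sec:local} proves that the transfer is local.
Theorem~\ref{thm:main} is proved in Section~\ref{sec:recovery} and
Theorem~\ref{thm:time} in Section~\ref{sec:time}.

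\section{Boundary values of the shear modulus and an exterior extension}
\label{sec:boundary}

The hypotheses of Theorem~\ref{thm:main} are in force in this section. We test
the boundary maps on a singular field that solves every static Lam\'e system
with constant coefficients.

\begin{lemma}\label{lem:boundary}
The function $\psi=\mu_1-\mu_2$ and its gradient vanish on $\partial\Omega$.
\end{lemma}

\begin{proof}
For $y\notin\overline\Omega$ let $u=\nabla|x-y|^{-1}$. This field is harmonic
and divergence free, with $|u|^2=|x-y|^{-4}$ and
$|\varepsilon(u)|^2=6|x-y|^{-6}$. Hence
\[
 P_ju=2(\nabla\mu_j\cdot\nabla)u+W_ju
 =2\sum_k\partial_k\bigl((\partial_k\mu_j)u\bigr)+(W_j-2\Delta\mu_j)u,
\]
and $\|P_ju\|_{H^{-1}(\Omega)}\le C\|u\|_\Omega$. The solution for the $j$th
medium with the same trace as $u$ is therefore $u+z_j$, where $z_j\in H^1_0$ and
$\|z_j\|_{H^1}\le C\|u\|_\Omega$. By \eqref{eq:DN},
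\[
 \langle\Lambda_ju,u\rangle
 =\mathfrak a_j(u,u)-\int_\Omega W_j|u|^2\,dx-\langle P_ju,z_j\rangle
 =12\int_\Omega\frac{\mu_j\,dx}{|x-y|^{6}}+O(\|u\|_\Omega^2).
\]
Subtracting these identities, we obtain, uniformly in $y$,
\begin{equation}\label{eq:singular}
 \Bigl|\int_\Omega\frac{\psi\,dx}{|x-y|^{6}}\Bigr|
 \le C\int_\Omega\frac{dx}{|x-y|^{4}} .
\end{equation}

Let $x_0$ be a boundary point with a tangent plane and outward normal $\nu$.
Such points are dense by Rademacher's theorem. As $\delta\to0$, the indicator
of $\Omega_\delta=(\Omega-x_0)/\delta$ tends almost everywhere to that of
$\{z\cdot\nu<0\}$, and $|z-\nu|\ge1/2$ on $\Omega_\delta$ for small $\delta$.
For $y=x_0+\delta\nu$, inequality \eqref{eq:singular} becomes
\begin{equation}\label{eq:blowup}
 \int_{\Omega_\delta}\frac{\psi(x_0+\delta z)}{|z-\nu|^{6}}\,dz=O(\delta^2).
\end{equation}
Dominated convergence gives $\psi(x_0)=0$. Thus $\psi=0$ on $\partial\Omega$,
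and so $\nabla\psi(x_0)=\alpha\nu$ for some $\alpha\in\R$. Now divide
\eqref{eq:blowup} by $\delta$ and use $|\psi(x_0+\delta z)|\le C\delta|z|$. In
the limit,
\[
 \alpha\int_{z\cdot\nu<0}\frac{z\cdot\nu}{|z-\nu|^{6}}\,dz=0,
\]
so $\alpha=0$. Continuity of $\nabla\psi$ finishes the proof.
\end{proof}

Extend $\log\mu_1$ to a function in $W^{2,\infty}(\R^3)$, and put
\begin{equation}\label{eq:extension}
 \mu_2=\mu_1,\qquad \lambda_j=W_j=0\qquad\text{outside }\Omega .
\end{equation}
By Lemma~\ref{lem:boundary}, the zero extension of $\psi$ lies in
$W^{2,\infty}(\R^3)$, and hence so does $\mu_2$. The functions $\mu_j$ and
$\lambda_j+2\mu_j$ are bounded and bounded away from zero. Jumps of $\lambda_j$
and $W_j$ are harmless, because these coefficients are never differentiated.
Fix an open ball $B\supset\overline\Omega$.

\section{The Dirac reduction and the transfer of solutions}\label{sec:dirac}

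In this section we rewrite the extended elastic equation as a first-order
system and express the equality $\Lambda_1=\Lambda_2$ in terms of its solutions.

\subsection{The eight-component system}

For one medium, define the bounded coefficients
\begin{equation}\label{eq:coefficients}
 \begin{gathered}
 m=\sqrt\mu,\qquad b=\nabla\log m,\qquad
 \kappa=\frac{\mu}{\lambda+2\mu},\qquad \beta=(1-3\kappa)b,\\
 Q=2\nabla b+(5-9\kappa)\,b\otimes b+\Bigl(\dv b+|b|^2-\frac W\mu\Bigr)I .
 \end{gathered}
\end{equation}

\begin{lemma}\label{lem:reduction}
Let $u\in H^1_{\rm loc}(B)$ and $v=mu$, and define $r$ by
$\dv v=\kappa r+\beta\cdot v$. Then, in $H^{-1}_{\rm loc}(B)$,
\begin{equation}\label{eq:reduction}
 m^{-1}Pu=\nabla r-\curl\curl v+r\beta-Qv .
\end{equation}
\end{lemma}

\begin{proof}
Put $d=m\dv u$. Since $\dv v=d+b\cdot v$, we have $d=\kappa(r-3b\cdot v)$. The
product rule gives
\[
 Pu=\dv(\mu\nabla u)+\nabla(ms)-(\dv u)\nabla\mu-(\nabla^2\mu)u+Wu,
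\]
where $ms=(\lambda+\mu)\dv u+\nabla\mu\cdot u$. As $\nabla\mu=2\mu b$,
\[
 s=(\kappa^{-1}-1)d+2b\cdot v=r-d-b\cdot v=r-\dv v .
\]
Using $\dv(\mu\nabla u)=m\Delta v-(\Delta m)v$, we find
\[
 m^{-1}Pu=\Delta v+\nabla s+(s-2d)b
 -\Bigl(\frac{\nabla^2\mu}{\mu}+\frac{\Delta m}{m}I-\frac W\mu I\Bigr)v .
\]
Formula \eqref{eq:reduction} follows on substituting
\begin{align*}
 \Delta v+\nabla s&=\nabla r-\curl\curl v,&
 s-2d&=(1-3\kappa)r+(9\kappa-1)\,b\cdot v,\\
 \mu^{-1}\nabla^2\mu&=2\nabla b+4\,b\otimes b,&
 m^{-1}\Delta m&=\dv b+|b|^2. \qedhere
\end{align*}
\end{proof}

Write an element of $\HH^2$ as $U=(\eta+v,\,-r+q)$, with $\eta,r\in\R$ and
$v,q\in\R^3$. Define a bounded real $8\times8$ matrix $V$ by
\begin{equation}\label{eq:V}
 VU=\bigl(-(\kappa r+\beta\cdot v)+q,\ r\beta-Qv\bigr).
\end{equation}
By \eqref{eq:dirac}, the equation $\cD U=VU$ is the system
\begin{equation}\label{eq:system}
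 \dv v=\kappa r+\beta\cdot v,\qquad \nabla\eta+\curl v=q,\qquad
 \dv q=0,\qquad \curl q-\nabla r=r\beta-Qv .
\end{equation}
The first two equations express $r$ and $q$ in terms of $\eta$ and $v$. The
third then says that $\Delta\eta=0$. Since $\curl\nabla\eta=0$,
Lemma~\ref{lem:reduction} shows that the fourth says that $P(v/m)=0$. Thus a
solution of $\cD U=VU$ is the same thing as a harmonic function together with
an elastic displacement.

\subsection{The transfer}

For the two media set
\begin{equation}\label{eq:N}
 \cL_j=\cD-V_j,\qquad \cN_j=\{U\in L^2(B;\HH^2):\cL_jU=0\text{ in }B\}.
\end{equation}

\begin{proposition}\label{prop:transfer}
If $\Lambda_1=\Lambda_2$, then for every $U\in\cN_1$ there is
$\widetilde U\in\cN_2$ with the same component $\eta$ and with
$\widetilde U-U\in H^1_0(B)$.
\end{proposition}

\begin{proof}
The field $u=v/m_1\in H^1_{\rm loc}(B)$ solves $P_1u=0$. Let $\widetilde u=u$
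outside $\Omega$. In $\Omega$, let $\widetilde u$ solve $P_2\widetilde u=0$ with
the same trace as $u$. Then $\widetilde u\in H^1_{\rm loc}(B)$. When
$P_2\widetilde u$ and $P_1u$ are tested against a field in $C_c^\infty(B)$, the
integrals over $\Omega$ agree by \eqref{eq:DN}, and those over
$B\setminus\Omega$ agree by \eqref{eq:extension}. Hence $P_2\widetilde u=0$ in
$B$. Let $\widetilde U$ be the solution of $\cL_2\widetilde U=0$ associated with
$\eta$ and $\widetilde u$. It lies in $L^2(B)$ and $H^1_{\rm loc}(B)$, and it
equals $U$ outside $\overline\Omega$.
\end{proof}

\section{Locality of the transfer}\label{sec:local}

This section makes no use of the form \eqref{eq:V} of the potentials. Norms
without a subscript are those of $L^2(B)$, and elements of $H^1_0(B)$ are
extended by zero.

\begin{theorem}\label{thm:local}
Let $V_1,V_2$ be bounded measurable real $8\times8$ matrices on a ball $B$, and
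define $\cL_j,\cN_j$ by \eqref{eq:N}. Suppose that for every $U\in\cN_1$ there
is $\widetilde U\in\cN_2$ with $\widetilde U-U\in H^1_0(B)$. Then there is a
continuous matrix function $K$ on $B$, commuting with $J_1,J_2,J_3$, such that
\[
 \widetilde U-U=KU\qquad\text{for all }U\in\cN_1 .
\]
\end{theorem}

\subsection{Weighted estimates and duality}

For $0<\delta<1/2$ put $a_\delta=\delta|\log\delta|^{1/2}$.

\begin{lemma}\label{lem:carleman}
Let $\cL=\cD-V$ with $V\in L^\infty(B)$. For all $\zeta\in\R^3$ and
$g\in H^1_0(B)$,
\begin{equation}\label{eq:carleman}
 \|e^{\zeta\cdot x}g\|+\|e^{\zeta\cdot x}\cD g\|\le C\|e^{\zeta\cdot x}\cL g\| .
\end{equation}
Moreover, for every ball $B'$ of radius at most $10\delta$,
\begin{equation}\label{eq:smallball}
 \|e^{\zeta\cdot x}g\|_{B'}\le Ca_\delta\,e^{\delta|\zeta|}\,\|e^{\zeta\cdot x}\cL g\| .
\end{equation}
The constants depend only on $B$ and $\|V\|_{L^\infty}$.
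\end{lemma}

\begin{proof}
We may take $g\in C_c^\infty(B)$. Every positive orthonormal basis of imaginary
quaternions has the same multiplication table, so we may rotate the coordinates
and assume $\zeta=(\tau,0,0)$ with $\tau\ge0$. Then
\[
 -J_1\cD=\partial_1+S,\qquad S=J_2\partial_3-J_3\partial_2 .
\]
The operator $S$ is symmetric, commutes with $\partial_1$, and satisfies
$S^2=-\partial_2^2-\partial_3^2$. Let $\phi=\tau x_1+\gamma x_1^2/2$ and
$f=e^\phi g$. We have $(\partial_1f,Sf)=0$ and
$-2(\partial_1f,\phi'f)=\gamma\|f\|^2$, so
\begin{equation}\label{eq:square}
 \|e^\phi\cD g\|^2=\|(\partial_1+S-\phi')f\|^2
 =\|\partial_1f\|^2+\|(S-\phi')f\|^2+\gamma\|f\|^2 .
\end{equation}
The choice $\sqrt\gamma=\|V\|_{L^\infty}+1$ gives
$\|e^\phi g\|\le\|e^\phi\cL g\|$. The factor $e^{\gamma x_1^2/2}$ lies between
two positive constants on $B$, and $\cD g=\cL g+Vg$. This proves
\eqref{eq:carleman}.

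Now take $\gamma=0$, so that $f=e^{\zeta\cdot x}g$, and put
$N=\|e^{\zeta\cdot x}\cL g\|$. The symbol of $S$ is Hermitian with eigenvalues
$\pm|\xi'|$, where $\xi'=(\xi_2,\xi_3)$. By \eqref{eq:square},
\eqref{eq:carleman} and Plancherel's theorem,
\[
 \int(1+d(\xi)^2)|\widehat f(\xi)|^2\,d\xi\le CN^2,\qquad
 d(\xi)^2=\xi_1^2+(|\xi'|-\tau)^2 .
\]
Split $f=f_1+f_2$, where $\widehat f_1$ is the restriction of $\widehat f$ to
$\{d\le1/\delta\}$. Then $\|f_2\|_{\R^3}\le C\delta N$. On $\{d\le1/\delta\}$ we
have $|\xi'|\le\tau+1/\delta$, so cylindrical coordinates give
\[
 \int_{d\le1/\delta}\frac{d\xi}{1+d(\xi)^2}
 \le2\pi(\tau+\delta^{-1})\cdot\pi\log(1+\delta^{-2}).
\]
By the Cauchy--Schwarz inequality,
$\|f_1\|_{L^\infty}\le CN(\tau+\delta^{-1})^{1/2}|\log\delta|^{1/2}$. Since
$|B'|\le C\delta^3$, it follows that
$\|f\|_{B'}\le Ca_\delta(1+\delta\tau)^{1/2}N$, which implies
\eqref{eq:smallball}.
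\end{proof}

Both estimates remain true when the origin is moved, since this multiplies the
weight by a constant. They also apply to the transpose $\cL_1^T=\cD-V_1^T$. For
$\zeta=0$ they give $\|g\|_{H^1}\le C\|\cL_1^Tg\|$. Hence
$\cL_1^T:H^1_0(B)\to L^2(B)$ is injective with closed range. The orthogonal
complement of this range is $\cN_1$ by definition, so
\begin{equation}\label{eq:range}
 \cN_1^\perp=\cL_1^TH^1_0(B).
\end{equation}

\begin{lemma}\label{lem:approx}
Let $x_0\in B$, and let $M$ be a polynomial with values in $\HH^2$ such that
$\cD M=0$. There are $U_\delta\in\cN_1$ such that
$U_\delta(x_0+\delta y)\to M(y)$ in $L^2(\{|y|<1\})$ as $\delta\to0$. In
particular, $\{U(x_0):U\in\cN_1\}=\HH^2$.
\end{lemma}

\begin{proof}
Take $x_0$ as origin, and let $B_\delta=\{|x|<\delta\}$ and
$M_\delta(x)=M(x/\delta)$. Let $f$ be the component of $M_\delta$ in
$L^2(B_\delta)$ orthogonal to the restrictions of $\cN_1$, extended by zero. By
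\eqref{eq:range}, $f=\cL_1^Tg$ with $g\in H^1_0(B)$. For every unit vector $n$,
estimate \eqref{eq:carleman} gives
$\|e^{\tau n\cdot x}g\|\le Ce^{\tau\delta}\|f\|$. Letting $\tau\to\infty$, we see
that $g=0$ where $n\cdot x>\delta$. So $g$ is supported in $\overline B_\delta$,
and Poincar\'e's inequality gives
$\|g\|\le C\delta\|\nabla g\|\le C\delta\|f\|$. Therefore
\[
 \|f\|^2=\int f\cdot M_\delta=\int g\cdot\cL_1M_\delta
 =-\int g\cdot V_1M_\delta\le C\delta\,\|f\|\,\|M_\delta\|_{B_\delta}.
\]
Thus the distance in $L^2(B_\delta)$ from $M_\delta$ to $\cN_1$ is
$O(\delta^{5/2})$, which proves the first assertion.

The rescaled fields solve Dirac systems with potentials of size $O(\delta)$. By
\eqref{eq:holder} they are equicontinuous near $y=0$, so $U_\delta(0)\to M(0)$.
Taking $M$ constant shows that the subspace $\{U(0):U\in\cN_1\}$ is dense in
$\HH^2$, hence equal to it.
\end{proof}

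\subsection{The local estimate}

Under the hypothesis of Theorem~\ref{thm:local}, the difference
$w=\widetilde U-U\in H^1_0(B)$ satisfies
\begin{equation}\label{eq:w}
 \cL_2w=(V_2-V_1)U .
\end{equation}
By \eqref{eq:carleman}, $w$ is uniquely determined by $U$ and depends linearly
on it.

\begin{proposition}\label{prop:local}
Let $x_0\in B$ and $B_t=B(x_0,t)$. If $0<\delta<1/2$ and $B_{10\delta}\subset B$,
then
\[
 \|w\|_{B_\delta}\le C|\log\delta|\,\|U\|_{B_{10\delta}}
 \qquad\text{for all }U\in\cN_1 .
\]
\end{proposition}

\begin{proof}
Take $x_0$ as origin. Fix $\varphi\in L^2(B_\delta)$ of norm one, and consider
the linear functional $\ell(U)=\int_{B_\delta}\varphi\cdot w\,dx$ on $\cN_1$.

\smallskip\noindent\emph{A representative for each weight.}
By \eqref{eq:smallball} and \eqref{eq:w}, for every $\zeta\in\R^3$,
\[
 |\ell(U)|\le e^{\delta|\zeta|}\|e^{\zeta\cdot x}w\|_{B_\delta}
 \le Ca_\delta e^{2\delta|\zeta|}\|e^{\zeta\cdot x}U\| .
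\]
The Riesz representation theorem gives $f_\zeta\in L^2(B)$ with
\begin{equation}\label{eq:fzeta}
 \ell(U)=\int_Bf_\zeta\cdot U\,dx\quad(U\in\cN_1),\qquad
 \|e^{-\zeta\cdot x}f_\zeta\|\le Ca_\delta e^{2\delta|\zeta|}.
\end{equation}
By \eqref{eq:range}, $f_\zeta-f_0=\cL_1^Tg_\zeta$ for a unique
$g_\zeta\in H^1_0(B)$, and $g_0=0$. If $|\zeta-\zeta'|\le1$, the weights
$e^{-\zeta\cdot x}$ and $e^{-\zeta'\cdot x}$ are comparable on $B$.
Lemma~\ref{lem:carleman}, applied to
$\cL_1^T(g_\zeta-g_{\zeta'})=f_\zeta-f_{\zeta'}$, then gives
\begin{equation}\label{eq:step}
 \|e^{-\zeta\cdot x}(g_\zeta-g_{\zeta'})\|\le Ca_\delta e^{2\delta|\zeta|},\qquad
 \|e^{-\zeta\cdot x}(g_\zeta-g_{\zeta'})\|_{B_{10\delta}}
 \le Ca_\delta^2e^{3\delta|\zeta|}.
\end{equation}

\smallskip\noindent\emph{Limits in six half-spaces.}
For $n\in\{\pm e_1,\pm e_2,\pm e_3\}$ let
$\Pi_n=\{x\in B:n\cdot x<-4\delta\}$. On $\Pi_n$ we have
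$e^{kn\cdot x}\le e^{-4\delta k}$ for $k=0,1,2,\dots$. Hence
\eqref{eq:fzeta} and \eqref{eq:step} give
\begin{gather*}
 \|f_{kn}\|_{\Pi_n}+\|g_{(k+1)n}-g_{kn}\|_{\Pi_n}\le Ca_\delta e^{-2\delta k},\\
 \|g_{(k+1)n}-g_{kn}\|_{\Pi_n\cap B_{10\delta}}\le Ca_\delta^2e^{-\delta k}.
\end{gather*}
As $k\to\infty$, therefore, $f_{kn}\to0$ in $L^2(\Pi_n)$, and $g_{kn}$ converges
in $L^2(\Pi_n)$ to a field whose norm on $\Pi_n\cap B_{10\delta}$ is at most
$Ca_\delta^2/\delta$.

These limits agree on overlaps. Indeed, divide the segment from $kn$ to $kn'$
into $2k$ steps of length at most one. Each $\zeta$ on the segment satisfies
$|\zeta|\le k$, and $\zeta\cdot x\le-4\delta k$ for $x\in\Pi_n\cap\Pi_{n'}$. The
first bound in \eqref{eq:step} yields
\[
 \|g_{kn}-g_{kn'}\|_{\Pi_n\cap\Pi_{n'}}\le Ck\,a_\delta e^{-2\delta k}\longrightarrow0 .
\]
The six limits thus define one field $g$ on $B\setminus[-4\delta,4\delta]^3$.
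This set contains $B\setminus B_{8\delta}$, and
\begin{equation}\label{eq:g}
 \|g\|_{B_{10\delta}\setminus B_{8\delta}}\le Ca_\delta^2/\delta .
\end{equation}

\smallskip\noindent\emph{A local formula for $\ell$.}
Choose $\chi\in C_c^\infty(B_{10\delta})$ with $0\le\chi\le1$, $\chi=1$ on
$B_{8\delta}$ and $|\nabla\chi|\le C/\delta$. By a partition of unity, write
$1-\chi=\sum_n\chi_n$ on $\overline B$, where $\chi_n$ is smooth and supported in
$\{n\cdot x<-4\delta\}$. For $U\in\cN_1$ we have
$\cL_1(\chi_nU)=(\nabla\chi_n)U$, where the gradient acts by left multiplication
as an imaginary quaternion. Since $g_{kn}\in H^1_0(B)$,
\[
 \int_B(f_{kn}-f_0)\cdot\chi_nU\,dx=\int_Bg_{kn}\cdot(\nabla\chi_n)U\,dx .
\]
Let $k\to\infty$ and sum over $n$, using $\sum_n\nabla\chi_n=-\nabla\chi$. We
obtain
\[
 \ell(U)=\int_Bf_0\cdot U\,dx
 =\int_{B_{10\delta}}f_0\cdot\chi U\,dx
  +\int_{B_{10\delta}\setminus B_{8\delta}}g\cdot(\nabla\chi)U\,dx .
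\]
By \eqref{eq:fzeta} and \eqref{eq:g},
\[
 |\ell(U)|\le C(a_\delta+a_\delta^2/\delta^2)\|U\|_{B_{10\delta}}
 \le C|\log\delta|\,\|U\|_{B_{10\delta}} .
\]
Taking the supremum over $\varphi$ proves the proposition.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}

\begin{proof}
By \eqref{eq:holder}, both $U$ and $w$ are locally of class $C^{1/2}$. If
$U(x_0)=0$, then $\|U\|_{B_{10\delta}}=O(\delta^2)$, and
Proposition~\ref{prop:local} gives
\[
 \delta^{-3/2}\|w\|_{B_\delta}=O(\delta^{1/2}|\log\delta|)\longrightarrow0 .
\]
So $w(x_0)=0$. Together with Lemma~\ref{lem:approx}, this shows that
$w(x_0)=K(x_0)U(x_0)$ for a unique matrix $K(x_0)$ independent of $U$. Eight
solutions whose values form a basis at $x_0$ also form a basis at nearby
points. Hence $K$ is continuous.

Fix $p\in\HH^2$ and put $M(y)=y_1p-y_2J_3p$. Then $\cD M=(J_1-J_2J_3)p=0$. Take
$U_\delta$ from Lemma~\ref{lem:approx}, and let $w_\delta=KU_\delta$. The fields
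$w_\delta(x_0+\delta y)$ converge to $K(x_0)M(y)$ in $L^2(\{|y|<1\})$. By
\eqref{eq:w}, their images under $\cD$ in the variable $y$ are $O(\delta)$ in the
same space. Consequently
\[
 0=\cD\bigl(K(x_0)M\bigr)=J_1K(x_0)p-J_2K(x_0)J_3p
 =J_2\bigl(J_3K(x_0)-K(x_0)J_3\bigr)p .
\]
Thus $K$ commutes with $J_3$, and by cyclic permutation with $J_1$ and $J_2$.
\end{proof}

\section{Recovery of the coefficients and completion of the proof}
\label{sec:recovery}

We return to the potentials \eqref{eq:V}. The harmonic component first gives
$K=0$, and the coefficients are then read from the identity $V_1=V_2$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:transfer} and Theorem~\ref{thm:local}, for every
$U\in\cN_1$,
\[
 \widetilde U-U=\bigl(\widetilde v-v,\ (r-\widetilde r)+(\widetilde q-q)\bigr)
 =(K_1U,K_2U).
\]
Here $K_1(x),K_2(x):\HH^2\to\HH$ commute with left multiplication by
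quaternions. The range of such a map is a left ideal of $\HH$, so it is either
$\{0\}$ or $\HH$. The values $U(x)$ fill $\HH^2$ by Lemma~\ref{lem:approx}, and
$K_1U=\widetilde v-v$ is purely imaginary. Hence $K_1=0$ and $\widetilde v=v$.
The second equation of \eqref{eq:system} now gives $\widetilde q=q$. So $K_2U$
is real, and $K_2=0$ as well.

Therefore $w=0$, and \eqref{eq:w} gives $(V_2-V_1)U=0$ for all $U\in\cN_1$. Near
each point, eight of these solutions form a basis. Thus $V_1=V_2$ almost
everywhere, and by \eqref{eq:V},
\begin{equation}\label{eq:equal}
 \kappa_1=\kappa_2,\qquad Q_1=Q_2 .
\end{equation}

The field $X=b_1-b_2=\frac12\nabla\log(\mu_1/\mu_2)$ is Lipschitz and vanishes
outside $\overline\Omega$. By \eqref{eq:coefficients}, the off-diagonal entries
of $Q_1=Q_2$ give
\[
 |\partial_kX_i|\le C|X|\qquad(i\ne k).
\]
Let $E=e^{t(x_1+x_2+x_3)}$ with $t>0$. For each $i$ choose $k\ne i$. Integration
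by parts gives
\[
 t\int E^2X_i^2\,dx=-\int E^2X_i\,\partial_kX_i\,dx\le C\int E^2|X|^2\,dx .
\]
Summing over $i$ and taking $t$ large, we get $X=0$. Hence $\mu_1/\mu_2$ is
constant on $\R^3$, and the constant is $1$ by \eqref{eq:extension}. The first
identity in \eqref{eq:equal} now gives $\lambda_1=\lambda_2$. The second gives
$W_1=W_2$, that is, $\rho_1=\rho_2$.
\end{proof}

\begin{remark}
The sign of $W$ played no role. Taking $W=0$ gives the static uniqueness theorem
of \cite{OpenAI,DD} for Lam\'e parameters satisfying \eqref{eq:class}.
\end{remark}

\section{Finite-time uniqueness}\label{sec:time}

We deduce Theorem~\ref{thm:time} by showing that the response determines the
map \eqref{eq:DN} at a small frequency. The one additional external result is
the following case of the unique continuation theorem of Eller, Isakov,
Nakamura and Tataru \cite{EINT}.

\begin{theorem}[\cite{EINT}]\label{thm:EINT}
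Let $\lambda,\mu,\rho$ be time-independent $C^4$ functions with $\mu$,
$3\lambda+2\mu$ and $\rho$ positive. Let $u$ be a $C^3$ solution of
$\rho\,\partial_t^2u=\dv\sigma(u)$ near $(t_*,x_*)$, and let $\Psi$ be smooth near
this point with $|\partial_t\Psi|<c_S|\nabla_x\Psi|$ there. If $u$ vanishes on the
side $\Psi<\Psi(t_*,x_*)$, then $u$ vanishes near $(t_*,x_*)$.
\end{theorem}

The condition on $\Psi$ makes its level surface noncharacteristic for both wave
speeds, since $\lambda+2\mu>\mu$.

\subsection{Density of the terminal states}

For one medium let $\cH=L^2(\Omega,\rho\,dx;\R^3)$, with inner product
$(\cdot,\cdot)$. Let $A$ be the positive definite self-adjoint operator in $\cH$
defined by the form $\mathfrak a$ on $H^1_0(\Omega)$. Let $Gh\in H^1(\Omega)$ be
the static solution with trace $h$, so that $\mathfrak a(Gh,\cdot)=0$ on
$H^1_0(\Omega)$. Extend controls and waves by zero to $t\le0$. Then
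\[
 u^f(t)=Gf(t)-\int_0^tA^{-1/2}\sin\bigl((t-s)\sqrt A\bigr)Gf''(s)\,ds
\]
is smooth in $t$ with values in $H^1(\Omega)$. The wave equation and
\eqref{eq:response} give
\begin{equation}\label{eq:lift}
 Gf=u^f+A^{-1}\partial_t^2u^f,\qquad
 \langle Rf,h\rangle=\mathfrak a(Gf,Gh)+(\partial_t^2u^f,Gh).
\end{equation}

\begin{lemma}\label{lem:dense}
If $T>\tau_S$, then the states $u^f(T)$ with
$f\in C_c^\infty((0,T);H^{1/2}(\partial\Omega))$ are dense in $\cH$.
\end{lemma}

\begin{proof}
Let $y$ be orthogonal to these states, and put
$z(t)=A^{-1/2}\sin((t-T)\sqrt A)y$. For $f=\phi(t)h$ the orthogonality reads
$\int_0^T\phi''(t)(z(t),Gh)\,dt=0$. So $(z(t),Gh)$ is affine on $(0,T)$. Being
continuous and odd about $T$, it is affine on $(0,2T)$. It follows that
$\partial_t^2(z,\Phi)+\mathfrak a(z,\Phi)=0$ on $(0,2T)$ for $\Phi=Gh$. The same
holds for $\Phi\in H^1_0(\Omega)$, and hence for all $\Phi\in H^1(\Omega)$.

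Extend the logarithms of $\mu$, $3\lambda+2\mu$ and $\rho$ to
$W^{5,\infty}(\R^3)$. The identity just proved says that the zero extension of
$z$ solves the wave equation in $(0,2T)\times\R^3$. Let $z_\epsilon$ be its
mollification in time at scale $\epsilon<T-\tau_S$, and put $T'=T-\epsilon$. By
interior elliptic regularity, $z_\epsilon$ is smooth in $t$ with values in
$H^5_{\rm loc}(\R^3)$ for $|t-T|<T'$, so it is a $C^3$ solution there.

For $0<\theta\le T'$, call $x$ a $\theta$-point if $z_\epsilon$ vanishes near
$(T-\theta,T+\theta)\times\{x\}$. Points outside $\overline\Omega$ are
$T'$-points. Suppose that $x$ is a $\theta$-point, that $c_S\ge c>0$ on
$\overline B(x,l)$, and that $l/c<\theta$. We claim that every $x'\in B(x,l)$ is a
$(\theta-l/c)$-point. Let $|t_0-T|<\theta-l/c$, and put
\[
 \Psi(t,\xi)=\sqrt{(t-t_0)^2+\alpha^2}+|\xi-x|/c,
\]
with $\alpha>0$ so small that $\Psi(t_0,x')\le l/c$. The compact set
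$\{\Psi\le l/c\}$ lies in $(T-\theta,T+\theta)\times\overline B(x,l)$. If it met
the support of $z_\epsilon$, then $\Psi$ would attain its minimum over that
support at a point with $\xi\ne x$. At this point
$|\partial_t\Psi|<1\le c_S|\nabla_\xi\Psi|$, which contradicts
Theorem~\ref{thm:EINT}. This proves the claim.

Each $x\in\Omega$ can be reached from outside $\overline\Omega$ by a path of shear
length less than $T'$. Apply the claim along a subdivision of the path, so fine
that the sum of the losses $l/c$ is still less than $T'$. We find that
$z_\epsilon$ vanishes near $(T,x)$. Hence $\partial_tz_\epsilon(T)=0$, and letting
$\epsilon\to0$ gives $y=\partial_tz(T)=0$.
\end{proof}

\subsection{Passage to a fixed frequency}

\begin{proof}[Proof of Theorem~\ref{thm:time}]
Fix $T$ with $\max_j\tau_{S,j}<T<\Tobs/2$. For two controls $f,f_*$ put
$I_j(t,s)=(u_j^f(t),u_j^{f_*}(s))_{\cH_j}$. By \eqref{eq:response},
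\[
 (\partial_t^2-\partial_s^2)I_j
 =\langle R_jf(t),f_*(s)\rangle-\langle R_jf_*(s),f(t)\rangle
 \qquad(t,s<\Tobs).
\]
The right side is independent of $j$, and $I_j=0$ for $s\le0$. By d'Alembert's
formula, $I_1(t,T)=I_2(t,T)$ for $t<\Tobs-T$. The case $t=T$ and
Lemma~\ref{lem:dense} give a unitary map $\cU:\cH_1\to\cH_2$ with
$\cU u_1^f(T)=u_2^f(T)$. The other values of $t$ and the same lemma then give
\begin{equation}\label{eq:unitary}
 \cU u_1^f(t)=u_2^f(t)\qquad(t<\Tobs-T).
\end{equation}

Extend a control supported in $(0,T)$ to be odd about $T$. Then
$u_j^f(T+s)+u_j^f(T-s)$ solves the wave equation, has zero trace and is even in
$s$. It therefore equals $2\cos(s\sqrt{A_j})u_j^f(T)$. By \eqref{eq:unitary} and
Lemma~\ref{lem:dense},
\[
 \cU\cos(s\sqrt{A_1})=\cos(s\sqrt{A_2})\,\cU\qquad(0<s<\Tobs-2T).
\]
By the spectral theorem, $2s^{-2}(I-\cos(s\sqrt A))y$ converges as $s\to0$ exactly
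when $y$ is in the domain of $A$, and the limit is $Ay$. Hence
$\cU A_1\cU^{-1}=A_2$.

Now evaluate \eqref{eq:lift} at $t=T$, for a control with an arbitrary value
$f(T)$. The first identity gives $\cU G_1=G_2$. The second then gives
$\mathfrak a_1(G_1h,G_1h')=\mathfrak a_2(G_2h,G_2h')$ for all $h,h'$.

Choose $\omega>0$ with $\omega^2$ below the spectra of $A_1$ and $A_2$. This
frequency is nonresonant for both media. The solution of $P_ju=0$ with trace $h$
is $G_jh+\omega^2(A_j-\omega^2)^{-1}G_jh$, so
\[
 \langle\Lambda_jh,h'\rangle=\mathfrak a_j(G_jh,G_jh')
 -\omega^2\bigl(G_jh+\omega^2(A_j-\omega^2)^{-1}G_jh,\ G_jh'\bigr)_{\cH_j}.
\]
The right side is the same for $j=1,2$. Thus $\Lambda_1=\Lambda_2$, and
Theorem~\ref{thm:main} applies.
\end{proof}

\end{document}
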